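\documentclass[a4paper,11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand\GW{\mathbf{GW}}
\renewcommand\P{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\one{\mathbf{1}}
\newcommand\rt{\text{\o}}
\newcommand\unif{\mathsf{UNIF}}
\newcommand\harm{\mathsf{HARM}}
\newcommand\cC{\mathcal{C}}
\newcommand\eps{\varepsilon}
\newcommand\dd{\,\mathrm{d}}
\DeclareMathOperator\ent{ent}

\title{Invariant measures and dimension drop for arbitrary flow rules on Galton-Watson trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

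\begin{abstract}
Let $m\in(1,\infty)$ be the mean of a reproduction law and $q_c\in[1,\infty]$ the supremum of the orders of its finite moments. We prove that every flow rule on the Galton-Watson tree with dimension greater than $(\log m)/q_c$ has an absolutely continuous invariant probability measure. Whenever $q_c$ is finite, we build a flow rule of dimension exactly $(\log m)/q_c$ with no such measure. This settles the conjecture of Lyons, Pemantle and Peres that only the limit uniform flow rule can have dimension $\log m$: it is true if $q_c>1$ and false if $q_c=1$, even under the $L\log L$ condition. The results extend to marked trees and to metrics given by random lengths. We also remove the integrability assumptions from Rousselin's theorems on the harmonic measure of trees with recursive lengths.
\end{abstract}

\noindent\emph{Keywords:} Galton-Watson tree, flow rule, invariant measure, Hausdorff dimension, dimension drop, harmonic measure.

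\noindent\emph{AMS 2010 subject classifications:} Primary 60J80, 37A50; secondary 28A78, 60J05.

\section{Introduction}

Let $T$ be a Galton-Watson tree without leaves, in which the number $\nu$ of children of a vertex has mean $m\in(1,\infty)$. If two rays that separate at height $n$ are put at distance $e^{-n}$, the set $\partial T$ of all rays has Hausdorff dimension $\log m$ almost surely. Many natural measures on $\partial T$ come from a \emph{flow rule}: a ray is grown from the root by choosing, at each step, a child of the current vertex with probabilities that are a fixed function of the whole subtree of that vertex. The exit ray of a transient random walk is the main example. One speaks of \emph{dimension drop} when the law of the ray has dimension less than $\log m$.

There is one known exception. The limit uniform rule $\unif$ has dimension $\log m$ when $\E[\nu\log\nu]<\infty$ \cite{Hawkes,LPP95}; otherwise its dimension is $0$ \cite{Aidekon}. Lyons, Pemantle and Peres conjectured in \cite[Section~7]{LPP95} that the dimension drops for every other flow rule. They proved it under an extra hypothesis: the Markov chain of the subtrees seen along the ray should have an invariant probability measure that is absolutely continuous with respect to the law of $T$.

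Since then, such measures have been built model by model. This was done for the simple random walk in \cite{LPP95}, for biased walks in \cite{LPP96,Lin19}, for walks in random environments in \cite{RouEnv}, and for some trees with random lengths in \cite{CLG,Lin14}. The closest work to ours is that of Rousselin \cite{Rou}. He considers rules that choose the child $i$ with probability proportional to $\phi(T[i])$, where $T[i]$ is the subtree of $i$. His main theorem \cite[Theorem~3.2]{Rou} gives an explicit invariant density when $\phi$ obeys a recursion with three algebraic properties and an integrability condition holds. To our knowledge, no existence criterion was available for general flow rules, and the conjecture was open.

We show that both questions are governed by the exponent
\[
q_c=\sup\{q\ge1:\E[\nu^q]<\infty\}\in[1,\infty].
\]
Theorem~\ref{thm:exist} states that \emph{every flow rule of dimension greater than $(\log m)/q_c$ has an absolutely continuous invariant probability measure}. Nothing is assumed about the rule except measurability; in return, we get no formula for the density. If $\nu$ has moments of all orders and the rule charges every vertex, the criterion is necessary and sufficient: an invariant measure exists exactly when the dimension is positive (Corollary~\ref{cor:all}). The idea is that, without an invariant measure, the ray spends almost all its time in a set of trees of arbitrarily small probability. A moment estimate shows that such a set leaves room for a dimension of at most $(\log m)/q_c$.

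In Section~\ref{sec:drop}, we deduce that the conjecture holds as soon as $q_c>1$ (Theorem~\ref{thm:drop}). The rule may depend on i.i.d.\ marks and may give zero mass to some vertices.

Section~\ref{sec:sharp} shows that the threshold is optimal for \emph{every} reproduction law with $q_c<\infty$. We build a function $\phi$ whose flow rule has dimension exactly $(\log m)/q_c$ and no invariant measure (Theorem~\ref{thm:sharp}). Its ray travels from one vertex of very large degree to the next. Such vertices also explain the results of \cite{Aidekon} and \cite{Liu} on the local dimensions of $\unif$. Taking $q_c=1$, we obtain the full answer (Corollary~\ref{cor:conj}): \emph{the conjecture of Lyons, Pemantle and Peres is true if and only if $\E[\nu^q]<\infty$ for some $q>1$}.

We work throughout with a family of metrics that also contains the length metric of \cite{Rou}; then $\log m$ is replaced by a Malthusian parameter. Section~\ref{sec:rec} returns to the trees with recursive lengths of that paper, and proves its dimension formulas and dimension drops under the sole assumption $m<\infty$.

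\section{Flow rules on marked Galton-Watson trees}

\subsection{Marked trees}

Our notation is close to that of \cite{Rou}. Vertices are finite words of positive integers, $\rt$ is the root, $|x|$ is the height of $x$, and $y\prec x$ means that $y$ is a strict ancestor of $x$. Trees are locally finite and have no leaves. Each vertex $x$ has $\nu_x$ children and carries a mark $\Gamma_x$ in a standard Borel space. The marked subtree of $t$ rooted at $x$ is $t[x]$.

Let $T$ be a marked Galton-Watson tree, of law $\GW$: the pairs $(\nu_x,\Gamma_x)$ are i.i.d. We omit the index for the root, and always assume
\[
\nu\ge1,\qquad 1<m=\E[\nu]<\infty .
\]
Each vertex has a \emph{lifetime} $\Lambda_x\in(0,\infty)$, which is a fixed measurable function of $\Gamma_x$. We assume that $\Lambda$ is independent of $\nu$, but the mark itself need not be. The \emph{birth time} of $x$ is $S(x)=\sum_{y\prec x}\Lambda_y$. The \emph{Malthusian parameter} is the number $\alpha>0$ defined by $m\,\E[e^{-\alpha\Lambda}]=1$. By the branching property, for non-negative $F$ and $g$,
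\begin{equation}\label{eq:many}
\E\Bigl[\sum_{|x|=n}F(S(x))\,g(T[x])\Bigr]
=m^n\,\E\bigl[F(\Lambda^{(1)}+\dots+\Lambda^{(n)})\bigr]\,\E[g(T)],
\end{equation}
where the $\Lambda^{(i)}$ are independent copies of $\Lambda$. In particular, an almost sure property of $T$ holds almost surely for all the subtrees $T[x]$ at once.

There is a constant $c>0$ such that, almost surely,
\begin{equation}\label{eq:linear}
S(x)\ge c|x|\quad\text{for all but finitely many }x\in T.
\end{equation}
Indeed, if $m\,\E[e^{-\Lambda/c}]\le e^{-2}$, then $\sum_x e^{|x|-S(x)/c}$ has finite expectation.

\subsection{Flows and their dimensions}

The vertex of height $n$ on a ray $\xi$ is $\xi_n$. If $z$ is the last common vertex of two distinct rays, we put them at distance $e^{-S(z)-\Lambda_z}$. For $\Lambda\equiv1$ this is the \emph{natural metric}, up to a constant factor, and $\alpha=\log m$.

The Hausdorff dimension of $\partial T$ is almost surely $\alpha$. The upper bound follows from \eqref{eq:many}. The lower bound is contained in \cite[Proposition~5.5]{Rou} when $\nu$ is bounded, and follows in general by keeping the first $K$ children of each vertex and letting $K\to\infty$.

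A \emph{flow} $\theta$ on $t$ is a Borel probability measure on $\partial t$, and $\theta(x)$ is the mass of the rays through $x$. For $e^{-S(\xi_{n+1})}\le r<e^{-S(\xi_n)}$, the closed ball of centre $\xi$ and radius $r$ consists of the rays through $\xi_n$. Hence, when $S(\xi_n)\to\infty$, the lower and upper local dimensions of $\theta$ at $\xi$ are
\[
\liminf_{n\to\infty}\frac{-\log\theta(\xi_n)}{S(\xi_{n+1})}
\qquad\text{and}\qquad
\limsup_{n\to\infty}\frac{-\log\theta(\xi_n)}{S(\xi_n)} .
\]
The Hausdorff dimension $\dim_{\mathrm H}\theta$ is the least dimension of a set of full measure. It equals the essential supremum of the lower local dimension (see \cite[Chapter~15]{LP}). The flow is \emph{exact-dimensional} if both local dimensions equal the same constant $\theta$-almost everywhere.

\begin{lemma}\label{lem:compare}
Let $w:t\to[0,\infty)$ satisfy $\sum_{x\in t}w(x)<\infty$, and let $\theta$ be a flow on $t$. For $\theta$-almost every $\xi$, we have $\theta(\xi_n)\ge w(\xi_n)$ for all large $n$.
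\end{lemma}
\begin{proof}
Since $\sum_n\theta\{\xi:\theta(\xi_n)<w(\xi_n)\}\le\sum_xw(x)$, the Borel-Cantelli lemma applies.
\end{proof}

Taking $w(x)=e^{-\beta S(x)}$ with $\beta>\alpha$, we see that almost surely every flow on $T$ has upper local dimension at most $\alpha$ almost everywhere.

\subsection{Flow rules and ergodic theory}

A \emph{flow rule} $\Theta$ assigns measurably to each marked tree $t$ a probability vector $(\Theta_t(i))_i$ on the children of its root. It defines a flow $\Theta_t$ through $\Theta_t(xi)=\Theta_t(x)\Theta_{t[x]}(i)$. These are the consistent flow rules of \cite{LPP95}. We identify two rules that agree $\GW$-almost surely. A rule is \emph{positive} if almost surely $\Theta_T(i)>0$ for all $i\le\nu$; this is part of the definition in \cite{Rou}. The rule \emph{generated} by a function $\phi>0$ is $\Theta_t(i)=\phi(t[i])/\sum_j\phi(t[j])$.

Given $T$, let $\Xi$ be a ray of law $\Theta_T$, and set
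\[
X_n=T[\Xi_n],\qquad S_n=S(\Xi_n),\qquad I_n=-\log\Theta_T(\Xi_n).
\]
The local dimensions at $\Xi$ are $\underline D=\liminf I_n/S_{n+1}$ and $\overline D=\limsup I_n/S_n$. They do not change if $(T,\Xi)$ is replaced by $X_k$ and the part of $\Xi$ that lies in it. The sequence $(X_n)$ is a Markov chain with kernel $P(t,\cdot)=\sum_i\Theta_t(i)\delta_{t[i]}$. We write $\P_\mu$ and $\E_\mu$ when $T$ has law $\mu$, and omit the index when $\mu=\GW$. By \eqref{eq:many},
\begin{equation}\label{eq:nonsing}
\GW P\le m\,\GW ,
\end{equation}
so $P$ preserves absolute continuity. From now on, an \emph{invariant measure} means a $P$-invariant probability measure that is absolutely continuous with respect to $\GW$.

\begin{lemma}[{\cite[Lemma~6.2]{LPP95}}]\label{lem:cob}
If $(Y_n)$ is a real stationary sequence and $Y_1-Y_0$ is bounded on one side by an integrable random variable, then $Y_1-Y_0$ is integrable with mean $0$.
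\end{lemma}

The next statement is essentially contained in \cite[Section~5]{LPP95} and \cite[Proposition~5.4]{Rou}. We give the argument because we also need it for rules that are not positive.

\begin{proposition}\label{prop:erg}
Let $\mu$ be an invariant measure. There are measurable functions $\ent$ and $\chi$ of the tree, with values in $[0,\log m]$ and $[c,\infty]$, which are $\P_\mu$-almost surely constant along $(X_n)$ and satisfy
\[
I_n/n\to\ent(T),\qquad S_n/n\to\chi(T),\qquad
\underline D=\overline D=D(T):=\ent(T)/\chi(T).
\]
Moreover $\E_\mu[\ent(T)]=\E_\mu[I_1]$ and $\E_\mu[\chi(T)]=\E_\mu[\Lambda]$. If $\Theta$ is positive, then $\mu$ is equivalent to $\GW$, it is the only invariant measure, and $\ent$ and $\chi$ are almost surely constant.
\end{proposition}
\begin{proof}
The law of $(T,\Xi)$ under $\P_\mu$ is preserved by the shift along the ray. Birkhoff's theorem for non-negative functions gives the two limits, as shift-invariant random variables with the stated means. Their bounds come from Lemma~\ref{lem:compare} with $w(x)=(m+\eps)^{-|x|}$ and from \eqref{eq:linear}. The value of the local dimensions follows.

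Let $Y$ be bounded and shift-invariant, and let $y(T)=\E_\mu[Y\mid T]$. Then $y(X_n)=\E_\mu[Y\mid T,\Xi_n]\to Y$, while $(y(X_n),Y)$ has the law of $(y(T),Y)$. Hence $Y=y(T)$: invariant variables are functions of the tree.

Now let $\Theta$ be positive. Suppose that $s=\GW(A)>0$ and that the chain stays in $A$ from almost every point of $A$. Then $T\in A$ forces $T[i]\in A$ for all $i\le\nu$, so $s\le\E[s^\nu]$ and $s=1$. Applied to the set where the density of $\mu$ is positive, this gives equivalence. Applied to invariant sets, it gives ergodicity. Finally, two equivalent ergodic measures are equal.
\end{proof}

\section{Invariant measures for flow rules of large dimension}

We first bound the dimension that a ray can gain while it stays in a small set of trees. The recursion on moments is of the kind used for multiplicative cascades \cite{KP}. The point here is that the small set makes the cross terms negligible.

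\begin{lemma}\label{lem:rare}
Let $q>1$ satisfy $\E[\nu^q]<\infty$, and let $\beta>\alpha/q$. There are $\eps_0>0$ and $L<\infty$ such that, for every Borel set $B$ with $\GW(B)\le\eps_0$ and every flow rule, almost surely for all large $n$,
\[
I_n\le\beta S_n+L\,\#\{1\le k\le n:X_k\notin B\}.
\]
\end{lemma}
\begin{proof}
Put $g=\one_B+e^{-L}\one_{B^c}$ and
\[
w(x)=e^{-\beta S(x)}\prod_{\rt\prec y\preceq x}g(T[y]),\qquad Z_n(T)=\sum_{|x|=n}w(x).
\]
By Lemma~\ref{lem:compare}, it suffices to choose $\eps_0$ and $L$ so that $\sum_n\E[Z_n]<\infty$. We have $Z_0=1$ and
\[
Z_{n+1}(T)=e^{-\beta\Lambda}\sum_{i=1}^{\nu}Y_i,\qquad Y_i=g(T[i])\,Z_n(T[i]),
\]
where the $Y_i$ are i.i.d.\ and independent of $(\nu,\Lambda)$. With $q'=q/(q-1)$, H\"older's inequality gives $\E[Y_1]\le\|g\|_{q'}\|Z_n\|_q$. Also $\|Y_1\|_q\le\|Z_n\|_q$.

Since $q\beta>\alpha$, the number $\rho=m\,\E[e^{-q\beta\Lambda}]$ is less than $1$. Choose $\delta>0$ with $(1+\delta)\rho<1$, and then $C_1$ such that $(a+b)^{q-1}\le(1+\delta)a^{q-1}+C_1b^{q-1}$ for all $a,b\ge0$. Fix $k\ge1$ and let $R=Y_2+\dots+Y_k$. By symmetry and independence,
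\begin{align*}
\E[(Y_1+\dots+Y_k)^q]&=k\,\E[Y_1(Y_1+R)^{q-1}]\\
&\le(1+\delta)k\,\E[Y_1^q]+C_1k\,\E[Y_1]\,\|R\|_q^{q-1}\\
&\le\bigl((1+\delta)k+C_1k^q\|g\|_{q'}\bigr)\,\E[Z_n^q].
\end{align*}
Therefore
\[
\E[Z_{n+1}^q]\le\bigl((1+\delta)\rho+C_1\E[\nu^q]\,\|g\|_{q'}\bigr)\,\E[Z_n^q].
\]
As $\|g\|_{q'}\le\eps_0^{1/q'}+e^{-L}$, the factor is less than $1$ for $\eps_0$ small and $L$ large. Then $\|Z_n\|_q$ decays geometrically.
\end{proof}

The second ingredient is a form of Neveu's decomposition of a Markov operator into a positive part and a null part (see \cite[Section~3.4]{Krengel}). We prove the version that we need, using Koml\'os's theorem \cite{Komlos}: a bounded sequence in $L^1$ has a subsequence whose arithmetic means converge almost surely to an integrable function.

Fix a flow rule. If it has no invariant measure, let $\cC=\emptyset$. Otherwise, choose an invariant measure $\mu_\Theta$, of density $f$, for which $\GW(f>0)$ is maximal, and let $\cC=\{f>0\}$. The maximum is attained because countable convex combinations of invariant measures are invariant. For the same reason, every invariant measure is carried by $\cC$.

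\begin{lemma}\label{lem:null}
For all $\eps,\delta>0$, there is a Borel set $A\subset\cC^c$ such that $\GW(\cC^c\setminus A)\le\eps$ and, almost surely,
\[
\limsup_{n\to\infty}\frac1n\#\{k\le n:X_k\in A\}\le\delta .
\]
\end{lemma}
\begin{proof}
Let $f_n$ be the density of $\frac1n\sum_{k<n}\GW P^k$. For some $n_1<n_2<\cdots$, the means $g_J=\frac1J\sum_{j\le J}f_{n_j}$ converge almost surely to an integrable function $g$. For each Borel set $E$,
\[
\Bigl|\int g_J\,P\one_E\dd\GW-\int_Eg_J\dd\GW\Bigr|\le\frac1J\sum_{j\le J}\frac1{n_j}\longrightarrow0 .
\]
If $g_J\to g$ uniformly on $E$, Fatou's lemma yields $\int g\,P\one_E\dd\GW\le\int_Eg\dd\GW$. By Egorov's theorem and \eqref{eq:nonsing}, this inequality extends to all $E$. Thus $(g\,\GW)P\le g\,\GW$, and equality holds because the total masses agree. It follows that $g=0$ almost everywhere on $\cC^c$.

By Egorov's theorem again, there is $A_0\subset\cC^c$ with $\GW(\cC^c\setminus A_0)\le\eps/2$ and $\int_{A_0}g_J\dd\GW\to0$. Hence $\int_{A_0}f_N\dd\GW\le\eps\delta/2$ for some $N$. This integral is the mean of $V=\frac1N\sum_{k<N}P^k\one_{A_0}$. By Markov's inequality, $A=A_0\cap\{V\le\delta\}$ satisfies $\GW(\cC^c\setminus A)\le\eps$.

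Apply the strong Markov property at the first visit to $A$. From \emph{any} starting point, the expected number of visits to $A$ at times $0,\dots,N-1$ is at most $N\delta$. Cut time into blocks of length $N$. The law of large numbers for bounded martingale differences then gives the result.
\end{proof}

\begin{theorem}\label{thm:exist}
Let $\Theta$ be any flow rule. Almost surely, either $X_n\in\cC$ for some $n$, or $\overline D\le\alpha/q_c$. In particular, if $\dim_{\mathrm H}\Theta_T>\alpha/q_c$ with positive probability, then $\Theta$ has an invariant measure.
\end{theorem}
\begin{proof}
For $q_c=1$, we already know that $\overline D\le\alpha$. Otherwise, let $1<q<q_c$ and $\beta>\alpha/q$, and take $\eps_0$ and $L$ from Lemma~\ref{lem:rare}. For $\delta>0$, let $A$ be given by Lemma~\ref{lem:null} with $\eps=\eps_0$, and put $B=\cC^c\setminus A$. If the chain never visits $\cC$, then $X_k\notin B$ is equivalent to $X_k\in A$. On this event, the two lemmas and \eqref{eq:linear} give $\overline D\le\beta+L\delta/c$ almost surely. The constant $L$ does not depend on $\delta$. Let $\delta\to0$, then $\beta\to\alpha/q$, and finally $q\to q_c$.
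\end{proof}

\begin{corollary}\label{cor:all}
Assume that $\nu$ has moments of all orders, and let $\Theta$ be a positive flow rule. Then $\Theta_T$ is almost surely exact-dimensional, with a deterministic dimension. For the natural metric, this dimension is positive if and only if $\Theta$ has an invariant measure.
\end{corollary}
\begin{proof}
If there is no invariant measure, then $\overline D=0$ by Theorem~\ref{thm:exist}. If there is one, Proposition~\ref{prop:erg} applies. The natural dimension is then $\E_\mu[I_1]$, which is positive since $I_1>0$ on $\{\nu\ge2\}$.
\end{proof}

\section{Dimension drop}\label{sec:drop}

Let $\mathcal F_n$ be generated by the pairs $(\nu_x,\Gamma_x)$ with $|x|<n$. The $(\mathcal F_n)$-martingale $W_n=\sum_{|x|=n}e^{-\alpha S(x)}$ has a limit $W=W(T)$, which satisfies
\begin{equation}\label{eq:W}
W(T)=e^{-\alpha\Lambda}\sum_{i=1}^\nu W(T[i]).
\end{equation}
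The probability that $W=0$ is a fixed point of $s\mapsto\E[s^\nu]$, so it is $0$ or $1$. It is $0$ exactly when $\E[\nu\log\nu]<\infty$ (see \cite{Lyons}). In that case $W$ generates a flow rule $\unif^\Lambda$, which is $\unif$ when $\Lambda\equiv1$, and which has dimension $\alpha$ \cite[Proposition~5.5]{Rou}. When $W=0$, we agree that every rule differs from $\unif^\Lambda$.

The following entropy inequality is a variant of \cite[Theorem~7.1]{LPP95} and \cite[Proposition~5.6]{Rou}. By working with the invariant density rather than with $W$, we need neither positivity nor the $L\log L$ condition.

\begin{proposition}\label{prop:rigid}
Let $\mu$ be an invariant measure for $\Theta$, with $\E_\mu[\Lambda]<\infty$. Then $\E_\mu[I_1]\le\alpha\,\E_\mu[\Lambda]$. If equality holds, then $W>0$ almost surely and $\Theta=\unif^\Lambda$.
\end{proposition}
\begin{proof}
Let $f$ be the density of $\mu$. The variable
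\[
R=\frac{e^{-\alpha\Lambda}f(X_1)}{f(T)\,\Theta_T(\Xi_1)}
\]
is $\P_\mu$-almost surely positive and finite, and
\begin{equation}\label{eq:R}
\E_\mu[R]=\E\Bigl[e^{-\alpha\Lambda}\sum_{i=1}^\nu f(T[i])\,\one_{\{f(T)\Theta_T(i)>0\}}\Bigr]\le m\,\E[e^{-\alpha\Lambda}]=1 .
\end{equation}
We have
\[
\log f(X_1)-\log f(X_0)=\log R+\alpha\Lambda-I_1\le R+\alpha\Lambda .
\]
By Lemma~\ref{lem:cob}, the left-hand side is integrable with mean $0$. Therefore
\[
\E_\mu[I_1]-\alpha\,\E_\mu[\Lambda]=\E_\mu[\log R]\le\E_\mu[R]-1\le0 .
\]
In case of equality, $R=1$ almost surely and \eqref{eq:R} is an equality. Consider the identity
\begin{equation}\label{eq:equal}
f(T)\,\Theta_T(i)=e^{-\alpha\Lambda}f(T[i]),\qquad i\le\nu .
\end{equation}
The first fact proves it where its left-hand side is positive, and the second where its left-hand side vanishes. So it holds $\GW$-almost surely. Summing over $i$ and iterating gives $f(T)=\sum_{|x|=n}e^{-\alpha S(x)}f(T[x])$. Hence $\E[f(T)\mid\mathcal F_n]=W_n$, and $f=W$. In particular $\E[W]=1$, so $W>0$ almost surely, and \eqref{eq:equal} says that $\Theta=\unif^\Lambda$.
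\end{proof}

\begin{theorem}\label{thm:drop}
Let $\Theta$ be a flow rule different from $\unif^\Lambda$. Assume one of the following:
\begin{enumerate}
\item $\E[\nu^q]<\infty$ for some $q>1$;
\item $\Theta$ is positive and has an invariant measure.
\end{enumerate}
Then there is a constant $d<\alpha$ such that $\overline D\le d$ almost surely. In particular, $\dim_{\mathrm H}\Theta_T\le d<\dim_{\mathrm H}\partial T$ almost surely.
\end{theorem}
\begin{proof}
In the second case, the dimension is $\E_\mu[I_1]/\E_\mu[\Lambda]$ by Proposition~\ref{prop:erg}. It is $0$ if the denominator is infinite, and less than $\alpha$ by Proposition~\ref{prop:rigid} otherwise.

We turn to the first case. If $\cC=\emptyset$, Theorem~\ref{thm:exist} gives the result. Otherwise, let $D$ be the function given by Proposition~\ref{prop:erg} for $\mu=\mu_\Theta$. It need not be constant, so we have to keep it away from $\alpha$. Let $B_s=\{t\in\cC:D(t)\ge s\}$. Since $D$ is constant along the chain, $\mu(\cdot\mid B_s)$ is invariant whenever $\GW(B_s)>0$.

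Suppose that $\GW(B_\alpha)>0$, and let $\mu'=\mu(\cdot\mid B_\alpha)$. Then $\alpha\,\E_{\mu'}[\Lambda]\le\E_{\mu'}[I_1]\le\log m$, which contradicts Proposition~\ref{prop:rigid}. Hence $\GW(B_s)\to0$ as $s\uparrow\alpha$.

Fix $\beta\in(\alpha/q,\alpha)$ and take $\eps_0$ from Lemma~\ref{lem:rare}. Choose $d\in(\beta,\alpha)$ with $\GW(B_d)\le\eps_0$. From almost every point of $B_d$ the chain stays in $B_d$, so Lemma~\ref{lem:rare} gives $D\le\beta$ almost everywhere on $B_d$. This forces $\GW(B_d)=0$.

Thus, almost surely, for every $x$ such that $T[x]\in\cC$, the flow $\Theta_{T[x]}$ has local dimension less than $d$ almost everywhere. So $\overline D\le d$ when the chain visits $\cC$. When it does not, $\overline D\le\alpha/q_c<d$ by Theorem~\ref{thm:exist}.
\end{proof}

\section{A flow rule at the threshold}\label{sec:sharp}

In this section $q_c<\infty$. Here is the idea, for the natural metric. Vertices with about $m^{n/q_c}$ children first appear near height $n$. A ray can go straight to one of them, and then gain an entropy of about $(n/q_c)\log m$ in a single step. It can afford to choose only among the children that allow it to do the same again, which keeps it in a rare set of trees. We let $n$ increase slowly along the ray, so that the chain is transient.

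\subsection{One scale}

Fix $c_0$ with $\P(\Lambda\le c_0)\ge1/2$. A \emph{scale} is a triple $(K,M,u)$, where $K,M\ge2$ are integers and $u>0$. We put $v=u+c_0$. By \eqref{eq:many}, for every $\beta>\alpha$,
\begin{equation}\label{eq:U}
U:=\E[\#\{x\in T:S(x)\le u\}]\le\frac{e^{\beta u}}{1-m\,\E[e^{-\beta\Lambda}]} .
\end{equation}
Call $x$ a \emph{hub} if $\nu_x\ge K$ and $\Lambda_x\le c_0$. Let $H$ be the set of trees that contain a hub $x$ with $S(x)\le u$. Such a hub is a \emph{target} of $t$ if
\begin{itemize}
\item no strict ancestor of $x$ is a hub;
\item $t[z]\notin H$ whenever $z$ is a sibling of a vertex $y$ with $\rt\prec y\preceq x$.
\end{itemize}
A tree has at most one target. Indeed, one target cannot be an ancestor of another, and two paths to targets cannot branch, by the second condition. Note also that the event that $x$ is the target of $T$ is the intersection of the event that the root of $T[x]$ is a hub with an event independent of $T[x]$.

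Let $G^0$ be the set of trees that have a target. Let $G^{k+1}$ be the set of those whose target has at least $M$ children $y$ with $t[y]\in G^k$. These sets decrease to a set $G\subset H$. By local finiteness, $t\in G$ if and only if $t$ has a target with at least $M$ children $y$ such that $t[y]\in G$. For $t\in G$ there are two cases.
\begin{itemize}
\item If the root is a hub, it is the target, and at least $M$ of the $t[i]$ lie in $G$.
\item Otherwise exactly one $t[i]$ lies in $G$. It contains the target of $t$, which is also its own target.
\end{itemize}
Let $Q$ be the Markov kernel on $G$ that moves to a uniformly chosen child whose subtree is in $G$. Its trajectories split into \emph{cycles}: the chain goes down to the target, then takes one of at least $M$ equally likely steps, which starts the next cycle. The vertices of a cycle, target included, have total lifetime at most $v$.

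\begin{lemma}\label{lem:scale}
For every sufficiently small $\eps>0$, there are scales with $K$ and $u$ both arbitrarily large such that
\[
M\le K/4,\qquad \log M\ge\Bigl(\frac{\alpha}{q_c+\eps}-4\eps\Bigr)v,\qquad 0<\GW(G)\le e^{-\eps v/2}.
\]
\end{lemma}
\begin{proof}
Since $\E[\nu^{q_c+\eps/2}]=\infty$, there are arbitrarily large $K$ with $\P(\nu\ge K)\ge2K^{-q_c-\eps}$. We let $K\to\infty$ along these values. The probability $\pi$ that the root is a hub tends to $0$ and is at least $K^{-q_c-\eps}$. Define $u$ by $\pi=e^{-(\alpha+2\eps)u}$. Then $u\to\infty$ and
\begin{equation}\label{eq:K}
K\ge e^{\alpha u/(q_c+\eps)} .
\end{equation}
By \eqref{eq:U}, $a:=\GW(H)\le\pi U=O(e^{-\eps u})$. This gives the upper bound on $\GW(G)$.

Next we bound $b:=\GW(G^0)$ from below. Let $\widetilde m=\E[\nu(1-a)^{\nu-1}\one_{\{\nu<K\}}]$, which tends to $m$. Summing over the possible targets of height $n$, we get, for every $n$,
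\[
b\ge\pi\,\widetilde m^{\,n}\,\P(\Lambda^{(1)}+\dots+\Lambda^{(n)}\le u).
\]
The probability measure $me^{-\alpha s}\,\P(\Lambda\in\mathrm ds)$ has a mean $\widehat\chi\in(0,\infty)$. Put $\tau=\eps/(4\alpha)$ and $n=\lfloor(1-\tau)u/\widehat\chi\rfloor$. The sum of $n$ independent variables with this tilted law lies in $[(1-2\tau)u,u]$ with probability tending to $1$. So, for large $K$,
\[
m^n\,\P(\Lambda^{(1)}+\dots+\Lambda^{(n)}\le u)\ge\tfrac12e^{(\alpha-\eps/2)u}.
\]
As $(\widetilde m/m)^n=e^{-o(u)}$, we obtain $b\ge\pi e^{(\alpha-\eps)u}=e^{-3\eps u}$ for large $K$.

Neither $a$ nor $b$ depends on $M$, and we now choose $M=\lfloor Kb/4\rfloor$. By \eqref{eq:K}, for $\eps$ small, $M$ tends to infinity and satisfies the stated bounds.

It remains to see that $\GW(G)>0$. The argument is the usual one for $M$-ary subtrees, see \cite{PD}. Suppose that $g_k:=\GW(G^k)\ge b/2$, which is true for $k=0$. A binomial variable $Y$ with parameters $K$ and $g_k$ has mean at least $Kb/2\ge2M$. By Chebyshev's inequality, $\P(Y<M)\le8/(Kb)\le1/2$ for large $K$. Hence $g_{k+1}\ge b\,\P(Y\ge M)\ge b/2$. In the limit, $\GW(G)\ge b/2$.
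\end{proof}

Write $\mathbb Q_t$ for the law of the chain with kernel $Q$ started from $t\in G$.

\begin{lemma}\label{lem:cycle}
Assume that $\GW(G)>0$. Let $B$ be a Borel set with $\delta=\GW(B\mid G)>0$, and let $\zeta$ be the first time $n$ at which some $X_n[i]$ belongs to $B$. For $0\le N\le\infty$,
\[
\sum_{n\le N}\int_G\mathbb Q_t(X_n\in\cdot\,,\ n\le\zeta)\,\GW(\mathrm dt)\le U\min(N+1,1/\delta)\,\GW .
\]
\end{lemma}
\begin{proof}
Let $T$ have law $\GW(\cdot\mid G)$. Condition on the position of the target, on its number of children, and on which of these children have their subtree in $G$. The subtrees that are in $G$ are then independent, with law $\GW(\cdot\mid G)$, and there are at least two of them. So the next cycle starts from a tree of law $\GW(\cdot\mid G)$. Independently of that tree, with probability at least $\delta$, one of the subtrees that were not chosen lies in $B$.

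Number the cycles from $0$, and start from the restriction $\GW|_G$. By induction, on the event that cycle $k$ starts no later than $\zeta$, the distribution of its initial tree is at most $(1-\delta)^k\,\GW|_G$. A cycle started from $t$ only visits subtrees $t[x]$ with $S(x)\le u$. By \eqref{eq:many}, cycle $k$ therefore contributes at most $(1-\delta)^kU\,\GW$. Only the cycles $k\le N$ can start by time $N$, and we sum over them.
\end{proof}

\subsection{Passing from one scale to the next}

Let $G_0$ be the set of all trees, $Q_0$ the kernel that picks a child uniformly, and $U_0=1$. The conclusion of Lemma~\ref{lem:cycle} holds for $(G_0,Q_0,U_0)$ with $\delta=\P(\nu\ge2)\,\GW(B)$. The proof is the same, with cycles of one step.

Apply Lemma~\ref{lem:scale} with values of $\eps$ tending to $0$. We can choose inductively scales $(K_j,M_j,u_j)$, $j\ge1$, with associated objects $v_j,U_j,G_j,Q_j$, such that
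\begin{gather}
M_j\le K_j/4,\qquad K_{j+1}\ge K_j,\qquad v_{j+1}\ge2v_j,\qquad
\liminf_{j\to\infty}\frac{\log M_j}{v_j}\ge\frac{\alpha}{q_c},\label{eq:choice1}\\
0<\GW(G_j)\prod_{i=0}^{j-1}\bigl(1+mU_i(jv_j+1)\bigr)\le2^{-j}.\label{eq:choice2}
\end{gather}
For \eqref{eq:choice2}, note that once the earlier scales are fixed, the product is a polynomial in $v_j$, whereas $\GW(G_j)$ is exponentially small in $v_j$.

Put $\delta_0=\P(\nu\ge2)\,\GW(G_1)$ and $\delta_j=\GW(G_{j+1}\mid G_j)$ for $j\ge1$. These numbers are positive. Indeed, with positive probability the root is a hub for scale $j+1$, hence for scale $j$, its first $M_j$ subtrees are in $G_j$, and the next $M_{j+1}$ are in $G_{j+1}$.

The \emph{level} of $t$ is $\ell(t)=\max\{j:t\in G_j\}$. By \eqref{eq:choice2}, almost surely all the subtrees of $T$ have finite level, and we only consider such trees. Let $\Theta^0$ be the flow rule that chooses uniformly among the children of maximal level. We write $\P^0$ for the corresponding law, and $\ell_n=\ell(X_n)$.

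\begin{lemma}\label{lem:levels}
For each $j$ there is $\gamma_j<\infty$ such that
\begin{equation}\label{eq:green}
\sum_{n\ge0}\P^0(X_n\in\cdot\,,\ \ell_n\le j)\le\gamma_j\,\GW .
\end{equation}
Moreover, $\P^0$-almost surely, $\ell_n\to\infty$ and $\underline D\ge\alpha/q_c$.
\end{lemma}
\begin{proof}
A tree of $G_j$ has a child subtree in $G_j$, so $(\ell_n)$ is non-decreasing. From a tree of level $j$, there are two possibilities. If some child has a higher level, the level increases; this is the case when a child subtree lies in $G_{j+1}$. If not, the step is made according to $Q_j$.

Let $\gamma_j(N)$ be the best constant in \eqref{eq:green} when the sum is restricted to $n\le N$, and let $\gamma_{-1}(N)=0$. Level $j$ is entered either at time $0$ or from a lower level. By \eqref{eq:nonsing}, on the event that it is entered by time $N$, the distribution of the entrance point is at most
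\begin{equation}\label{eq:entry}
\bigl(1+m\gamma_{j-1}(N)\bigr)\,\GW|_{G_j}.
\end{equation}
The strong Markov property and Lemma~\ref{lem:cycle} with $B=G_{j+1}$ give
\[
\gamma_j(N)\le\gamma_{j-1}(N)+\bigl(1+m\gamma_{j-1}(N)\bigr)\,U_j\min(N+1,1/\delta_j).
\]
By induction,
\[
1+m\gamma_j(N)\le\prod_{i=0}^j\bigl(1+mU_i\min(N+1,1/\delta_i)\bigr).
\]
Taking $N=\infty$ proves \eqref{eq:green}, and hence $\ell_n\to\infty$. Taking $N=\lfloor jv_j\rfloor$ in \eqref{eq:entry} and using \eqref{eq:choice2}, we see that level $j$ is entered by time $jv_j$ with probability at most $2^{-j}$. By the Borel-Cantelli lemma, $n>\ell_nv_{\ell_n}$ for all large $n$. Thus, by \eqref{eq:linear},
\begin{equation}\label{eq:slow}
v_{\ell_n}=o(n)=o(S_{n+1})\quad\text{almost surely.}
\end{equation}

Fix $0<d<\alpha/q_c$, and $j_0\ge1$ such that $\log M_j\ge dv_j$ for all $j\ge j_0$. Let $n_0$ be the first time at which the level is at least $j_0$, and let $n\ge n_0$. For $j\ge j_0$, the times $k\le n$ with $\ell_k=j$ form an interval. Suppose that it is not empty, and call it $[k_1,k_2]$. Let $r$ be the number of $k\in[k_1,k_2)$ such that $\Xi_k$ is a hub for scale $j$. Cutting after each of these times divides the interval into $r+1$ pieces, each of which is contained in a cycle. Hence $\sum_{k=k_1}^{k_2}\Lambda_{\Xi_k}\le(r+1)v_j$. Each of the $r$ steps out of a hub adds at least $\log M_j$ to $I_n$, so
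\[
I_{k_2}-I_{k_1}\ge r\,dv_j\ge d\Bigl(\sum_{k=k_1}^{k_2}\Lambda_{\Xi_k}-v_j\Bigr).
\]
Summing over $j$ and using $v_{j+1}\ge2v_j$, we get $I_n\ge d\,(S_{n+1}-S_{n_0}-2v_{\ell_n})$. By \eqref{eq:slow}, $\underline D\ge d$.
\end{proof}

The rule $\Theta^0$ is not positive. A small perturbation puts it in the class studied in \cite{Rou}.

\begin{theorem}\label{thm:sharp}
Assume that $q_c<\infty$. There is a measurable function $\phi>0$ whose flow rule $\Theta$ has no invariant measure, although $\Theta_T$ is almost surely exact-dimensional of dimension $\alpha/q_c$. There are uncountably many distinct flow rules of this kind.
\end{theorem}
\begin{proof}
Choose $\eta_j\in(0,1)$, $j\ge1$, such that $m\sum_j\eta_j\gamma_j\le1/2$, and let
\[
\phi(t)=\prod_{j=1}^{\ell(t)}\eta_j^{-1}.
\]
Call a step \emph{bad} if it goes to a child whose level is not maximal among its siblings. If the step from $t$ to $i$ is not bad, then $\Theta_t(i)\le\Theta^0_t(i)$. If it is bad and $j$ is the maximal level of the children, then $\Theta_t(i)\le\eta_j$ and $\ell(t)\le j$.

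Consequently, starting from $\GW$, the distribution of the tree reached by the first bad step is at most
\[
\sum_{j\ge1}\eta_j\sum_{n\ge0}\E^0\Bigl[\one_{\{\ell_n\le j\}}\sum_i\one_{\{X_n[i]\in\,\cdot\,\}}\Bigr]
\le\sum_{j\ge1}\eta_j\gamma_j\,m\,\GW\le\tfrac12\,\GW ,
\]
by \eqref{eq:green} and \eqref{eq:many}. By the strong Markov property, there are at least $k$ bad steps with probability at most $2^{-k}$. So their number is almost surely finite.

Almost surely, the last two conclusions of Lemma~\ref{lem:levels} hold for all the flows $\Theta^0_{T[x]}$, $x\in T$. The restriction of $\Theta_{T[x]}$ to the rays without bad steps is at most $\Theta^0_{T[x]}$. Along these rays, we also have $\Theta_T(xy)\le\Theta^0_{T[x]}(y)$. Taking the union over the countably many $x$, we conclude that under the rule $\Theta$ too, $\ell_n\to\infty$ and $\underline D\ge\alpha/q_c$ almost surely.

Under an invariant measure, $(\ell_n)$ would be a finite stationary sequence tending to infinity, which is impossible. So $\cC=\emptyset$, and Theorem~\ref{thm:exist} gives $\overline D\le\alpha/q_c$.

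Finally, we may multiply all the $\eta_j$ by the same $s\in(0,1]$. The variable $\ell(T)$ is finite and unbounded, so with positive probability $\nu\ge2$ and $\ell(T[1])\ne\ell(T[2])$. On this event, different values of $s$ give different ratios $\Theta_T(1)/\Theta_T(2)$.
\end{proof}

The construction uses only the lifetimes and the shape of the tree, and ignores the order of siblings. It therefore applies in the original setting of \cite{LPP95}.

\begin{corollary}\label{cor:conj}
Consider an unmarked Galton-Watson tree with the natural metric. The following are equivalent:
\begin{enumerate}
\item every flow rule other than $\unif$ satisfies $\dim_{\mathrm H}\Theta_T<\log m$ almost surely;
\item $\E[\nu^q]<\infty$ for some $q>1$.
\end{enumerate}
\end{corollary}
\begin{proof}
If $q_c>1$, apply Theorem~\ref{thm:drop}. If $q_c=1$, Theorem~\ref{thm:sharp} provides uncountably many rules of dimension $\log m$, and at most one of them is $\unif$.
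\end{proof}

For instance, the conjecture fails when $\P(\nu=k)$ is of order $k^{-2}(\log k)^{-3}$. For this law $\E[\nu\log\nu]$ is finite, so $\unif$ has both full dimension and an invariant measure.

\begin{remark}
For the natural metric, one may allow leaves and condition on survival. The vertices with infinitely many descendants form a leafless Galton-Watson tree with the same mean and the same boundary. Its exponent $q_c$ is also the same, because its reproduction law is a binomial thinning of $\nu$ conditioned to be positive. The finite subtrees can be recorded in the marks, which we allowed to depend on the number of children. Thus Theorems~\ref{thm:exist}, \ref{thm:drop} and~\ref{thm:sharp} cover this case as well.
\end{remark}

\section{Galton-Watson trees with recursive lengths}\label{sec:rec}

We recall the model of \cite[Section~5]{Rou}. The marks take values in $(1,\infty)$ and are independent of the numbers of children. The root is given a parent, and the edge from $x$ to its parent has resistance $\Gamma_x^{-1}\prod_{y\prec x}(1-\Gamma_y^{-1})$. Let $\phi(T)$ be the effective conductance from the parent of the root to infinity, and let $\Sigma=\sum_{i\le\nu}\phi(T[i])$. Almost surely $1<\phi(T)<\infty$ and
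\begin{equation}\label{eq:rec}
\phi(T)=h(\Gamma,\Sigma),\qquad\text{where }h(x,y)=\frac{xy}{x+y-1}.
\end{equation}
The harmonic measure of the associated random walk is given by the flow rule $\harm^\Gamma$ generated by $\phi$. The boundary carries the natural metric and the \emph{length metric}, which corresponds to $\Lambda=-\log(1-\Gamma^{-1})$.

Put $\kappa(x)=\E[h(x,\Sigma)]$ and $C=\E[\kappa(\phi(T))]$. By \cite[Theorem~3.2]{Rou}, if $C<\infty$, then $C^{-1}\kappa(\phi(T))$ is the density of an invariant measure. Theorems~5.2 and~5.8 of that paper assume $C<\infty$, which is checked there under polynomial tail bounds on $\Gamma$. The second theorem also assumes $\E[\nu\log\nu]<\infty$. Neither assumption is needed.

\begin{theorem}\label{thm:rec}
For every law of the marks and every reproduction law with $\nu\ge1$ and $1<m<\infty$, the constant $C$ is finite. The flow $\harm^\Gamma_T$ is almost surely exact-dimensional for both metrics. Its dimensions for the natural metric and the length metric are respectively
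\[
d_1=\frac1C\,\E\Bigl[\kappa(\phi(T))\log\frac{1-\Gamma^{-1}}{1-\Gamma^{-1}\phi(T)}\Bigr]
\quad\text{and}\quad
d_2=\frac{C\,d_1}{\E[-\kappa(\phi(T))\log(1-\Gamma^{-1})]},
\]
with $d_2=0$ if the denominator is infinite. Each is strictly less than the dimension of $\partial T$ for the same metric, unless $\nu$ and $\Gamma$ are both constant.
\end{theorem}
\begin{proof}
For $x,y\ge1$ we have $h(x,y)\le\min(x,y)$. Let $a_N=\E[\min(\phi(T),N)]$ for $N\ge1$. By \eqref{eq:rec},
\[
\min(\phi(T),N)\le\min\Bigl(\Gamma,\sum_{i\le\nu}\min(\phi(T[i]),N)\Bigr).
\]
Jensen's inequality, conditionally on $\Gamma$, gives $a_N\le\E[\min(\Gamma,ma_N)]$, that is, $1\le\E[\min(\Gamma/a_N,m)]$. Since $\E[\min(\Gamma/a,m)]\to0$ as $a\to\infty$, the sequence $(a_N)$ is bounded. Hence $C\le\E[\phi(T)]<\infty$.

Let $\mu$ be the invariant measure above. By Proposition~\ref{prop:erg}, the two dimensions are $\E_\mu[I_1]\le\log m$ and $\E_\mu[I_1]/\E_\mu[-\log(1-\Gamma^{-1})]$. Write
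\[
I_1=\log\frac{\Sigma}{\phi(T)}+\bigl(\log\phi(X_0)-\log\phi(X_1)\bigr).
\]
Since $\phi(T)\le\Sigma$, the bracket is at most $I_1$, so it has mean $0$ by Lemma~\ref{lem:cob}. By \eqref{eq:rec}, $\Sigma/\phi(T)=(1-\Gamma^{-1})/(1-\Gamma^{-1}\phi(T))$. This proves both formulas.

Let $\Lambda$ be the lifetime of either metric, and suppose that the dimension does not drop. We finish along the lines of \cite{Rou}. By the second case of Theorem~\ref{thm:drop}, $W>0$ and $\harm^\Gamma=\unif^\Lambda$. On $\{\nu\ge2\}$, the independent variables $(\phi/W)(T[1])$ and $(\phi/W)(T[2])$ are then equal, so $\phi/W$ is constant. By \eqref{eq:W}, $\phi(T)=e^{-\alpha\Lambda}\Sigma$, and \eqref{eq:rec} becomes
\[
\Sigma=\Gamma e^{\alpha\Lambda}-\Gamma+1 .
\]
The left-hand side is independent of $\Gamma$ and the right-hand side is a function of $\Gamma$, so $\Sigma$ is constant. As $\Sigma$ is a sum of $\nu$ i.i.d.\ positive terms, both $\phi(T)$ and $\nu$ are constant. Finally, $h(\cdot,\Sigma)$ is strictly increasing because $\Sigma>1$, so $\Gamma$ is constant too.
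\end{proof}

\end{document}
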